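\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\addtocounter{section}{-1}
\numberwithin{equation}{section}
\newcommand{\abz}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\smallskip\noindent{\sc Proof.}\ }
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\la}{\lambda}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cl}{cl}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Complete reductions of all coadjoint orbits and holomorphic
symplectic realizations of bihamiltonian structures}
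\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Two bivector fields on a manifold span a bihamiltonian structure if
each of their linear combinations is a Poisson tensor. Two kinds of
such structures occur in this paper.

A holomorphic symplectic manifold $(M,\omega)$ carries the structure
$J$ spanned by the real and imaginary parts of $c=\omega^{-1}$. Its
only local invariant is the dimension, and by itself it produces no
functions in involution. A structure is called complete, or Kronecker,
if at a generic point all nonzero complex combinations of its
generators have the same rank. By Bolsinov's criterion \cite{Bo}, the
Casimir functions of its members then form a completely integrable
system.

Panasyuk \cite{Pa1} showed that reduction can turn the first kind into
the second. Let $\g$ be a complex Lie algebra with a real form $\g_0$,
let $M\subset\g^*$ be a coadjoint orbit, and let $J'$ be the reduction
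of $J$ by the real group $G_0$. Theorem 7.1 of \cite{Pa1} assumes that
the set $\Sing\g^*$ of nonregular points has codimension at least
three. It states that $J'$ is complete away from a certain real
algebraic set $\mathcal R$, and that $J$ is a minimal realization of
$J'$. The set $\mathcal R$ contains every singular orbit, so the
theorem concerns generic orbits only. Later, a completeness criterion
for locally free actions was obtained in \cite{Pa2}. It was applied
there to diagonal actions on products of orbits, in particular generic
and semisimple ones. A related reduction for cotangent bundles of
homogeneous spaces is studied in \cite{MP}.

Our aim is to remove the restrictions on the orbit and on the action.
The main theorem (see 6.2) says the following.
\begin{itemize}
\item If $\g$ is reductive, then $J'$ is complete for {\em every}
coadjoint orbit and {\em every} real form. The orbit may be singular or
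nilpotent, and the action need not be locally free.
\item For an arbitrary $\g$ there is an exact pointwise criterion of
completeness. Generic orbits have complete reductions if and only if
$\codim\Sing\g^*\ge2$.
\item If $\g$ is simple and $M\ne\{0\}$, the realization is minimal if
and only if $M$ is regular.
\end{itemize}

We comment on the proof of the first assertion. After
complexification, $M$ becomes a product of two orbits with the diagonal
action. We treat any number of factors and prove that the classical
Gaudin system, supplemented by shifts of argument, is completely
integrable on every product of orbits (Theorem 4.2). A degeneration
reduces this to the isotropy of one fibre in a product of nilpotent
orbits. The isotropy holds because the Kirillov form, pulled back by a
family of nilpotent elements that is polynomial in a parameter, is
itself polynomial in the parameter (Proposition 3.3).

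This step adapts the idea behind the theorem of Laumon \cite{La} and
Ginzburg \cite{Gi} that the global nilpotent cone is lagrangian; see
\cite{BKV} for the parahoric case. The use of asymptotic cones
\cite{BK} for questions of completeness is taken from Panyushev and
Yakimova \cite{PY}.

The argument has two by-products. The Mishchenko--Fomenko algebra of
any regular element is complete on every orbit (Corollary 4.3). In
\cite{PY} this is proved for regular and closed orbits, and for all
orbits when the element is generic. We also obtain a uniform proof of
Elashvili's conjecture on the index of centralizers (Corollary 5.2).
That statement is known, but the proofs we are aware of
\cite{Ya,dG,ChM} involve case analysis and computer calculations. We do
not use it as an input.

Finally, we answer the converse question. It was conjectured in
\cite{Pa1} that a generic real-analytic complete structure is a
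reduction of a holomorphic symplectic one. Theorem 2.2 shows that this
holds locally for {\em every} real-analytic bihamiltonian structure,
complete or not, near every point. Realizations in symplectic
structures of other types were known for Kronecker structures
(\cite{Tu}, \cite[Section 9]{Pa3}) and for some Poisson--Nijenhuis
structures \cite{Pe}. Our proof solves a nonlinear Riemann problem on
$\PP^1$. This is a standard device of twistor theory, and Zakharevich
\cite{Za} applied it to Veronese webs. The $C^\infty$ case is not
treated here.

The paper is arranged in the following way. Section 1 collects the
definitions and the facts that we quote. Section 2 contains the
realization theorem; the later sections do not depend on it. Section 3
deals with families of nilpotent elements and Section 4 with products
of orbits. In Section 5 we compute the ranks of the reduced bivectors,
and in Section 6 we state and prove the main theorem.

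\section{Completeness, reductions and other preliminaries}

\abz{1.1. Definition.}
Let $J$ be spanned by $c_1,c_2$, and let $R_0$ be the largest rank
attained by a member of $J$ at any point. We call $J$ {\em complete at
$x$} if
$$\rank(\la_1c_1+\la_2c_2)(x)=R_0\quad\text{for all }
\la\in\C^2\setminus\{0\},$$
and {\em complete} if this holds on an open dense set.

We do not assume in advance that $c_1,c_2$ are independent. In a
complete structure they are automatically independent or both zero.

\abz{1.2. Definition} (\cite{Pa1}).
Let $(M,\omega)$ be holomorphic symplectic and $c=\omega^{-1}$. Let
$p:M\to M'$ be a real surjective submersion with connected fibres,
which form a foliation $\K$. Suppose that $c$ has a push-forward $c'$.
The structure $J'$ spanned by $\Re c',\Im c'$ is the {\em reduction} of
$J$, and $J$ is a {\em realization} of $J'$.

The foliation is {\em $CR$-generic} if $T^\C\K+T^{1,0}M=T^\C M$. A
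$CR$-generic realization of a complete structure is {\em minimal} if
$T^{1,0}\K=T^\C\K\cap T^{1,0}M$ is isotropic for $\omega$.

\abz{1.3.}
Let $V$ be a vector space, $K\subset V$ a subspace and
$\pi\in\bigwedge^2V$. The push-forward $\pi'\in\bigwedge^2(V/K)$ is the
restriction of the skew form $\pi$ to the annihilator
$K^\perp\subset V^*$. Thus
\begin{equation}\label{ker}
\ker\pi'=\{\alpha\in K^\perp:\ \pi^\sharp\alpha\in K\}.
\end{equation}

\abz{1.4. Lemma} (\cite{Bo}).
{\em Let $\pi_\la$ be skew forms on a complex vector space, linear in
$\la\in\C^2$. Let $L_0$ be the sum of the kernels of those $\pi_\la$
which have maximal rank. Then $L_0$ is isotropic for all $\pi_\la$. If
it is maximal isotropic for some $\pi_\nu$ of maximal rank, then all
$\pi_\la$ with $\la\ne0$ have the same rank.}

\pf By the classification of pencils \cite{Th}, the space is the sum of
a Kronecker part and a Jordan part, orthogonal for all $\pi_\la$. On
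the Kronecker part the rank is constant for $\la\neq0$, and $L_0$ is an
isotropic subspace of this part. The Jordan part is orthogonal to
$L_0$, so it is zero if $L_0$ is maximal isotropic. q.e.d.

\abz{1.5.}
Let $\g$ be the Lie algebra of a connected complex reductive group $G$
of rank $r$. Identify $\g^*$ with $\g$ by a nondegenerate invariant
symmetric form $\langle\,,\rangle$. An orbit $O$ has the Kirillov form
$\omega_O([\xi,x],[\eta,x])=\langle x,[\xi,\eta]\rangle$.

Let $f_1,\dots,f_r$ be homogeneous generators of $\C[\g]^G$, of degrees
$d_j$, and put $f=(f_1,\dots,f_r)$. We use the following results of
Kostant \cite{Ko}. Each fibre of $f$ consists of finitely many orbits.
The nilpotent cone is $\N=f^{-1}(0)$. The regular nilpotent elements
form one orbit, which is open in $\N$. This orbit lies in the closure
of $\C^*\Ad(G)a$ for every regular $a$.

For $a\in\g$ let $F_a$ be the family of coefficients of $t^k$,
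$k<d_j$, in the polynomials $f_j(x+ta)$. Its members are homogeneous of
positive degree in $x$, and they Poisson commute \cite{MF}.

\abz{1.6.}
Let $Z$ be a nonempty closed subvariety of a vector space. Its {\em
asymptotic cone} $Z^\infty$ is the zero set of the top-degree parts of
the polynomials vanishing on $Z$. One has $\dim Z^\infty=\dim Z$. A
homogeneous polynomial of positive degree that is constant on $Z$
vanishes on $Z^\infty$.

In particular, if $\cl O$ is the closure of an orbit in 1.5, then
$(\cl O)^\infty$ is a finite union of nilpotent orbits of dimension at
most $\dim O$.

\section{Realizations of real-analytic bihamiltonian structures}

\abz{2.1.}
We recall the Weinstein--Karasev realization of a single Poisson
bivector $R$ near $0\in\R^n$. Let $\varphi_t(x,\xi)$ be the solution of
$\dot x^j=\xi_iR^{ij}(x)$ with initial value $x$. Near the origin the
equation $u=\int_0^1\varphi_t(x,\xi)\,dt$ can be solved for $x$. Put
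$$\alpha_R(u,\xi)=x,\qquad \beta_R(u,\xi)=\varphi_1(x,\xi).$$
For the canonical bracket $\{\xi_i,u^j\}=\delta_i^j$ one has
\begin{equation}\label{KW}
\{\alpha_R^i,\alpha_R^j\}=R^{ij}\circ\alpha_R,\qquad
\{\alpha_R^i,\beta_R^j\}=0;
\end{equation}
see \cite{We}, \cite{Ka} and \cite[Theorem 1 and formula (3)]{CrM}. The
definition gives $\alpha_R(u,0)=u$ and
$\alpha_{tR}(u,\xi)=\alpha_R(u,t\xi)$, and the same for $\beta_R$.

Suppose that $R$ is a linear combination of the generators of a
real-analytic bihamiltonian structure. Then $\alpha_R,\beta_R$ are
analytic in $u$, $\xi$ and the coefficients of the combination. Hence
all these identities remain true for complex values.

\abz{2.2. Theorem.}
{\em Let $c_1',c_2'$ be real-analytic bivectors on an $n$-dimensional
manifold, all of whose linear combinations are Poisson. Then every
point has a neighbourhood on which they admit a holomorphic symplectic
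realization $(M,\omega)$ of complex dimension $2n$, with $CR$-generic
fibres and with $p_*\Re c=c_1'$, $p_*\Im c=c_2'$.}

\pf We may take the point to be $0\in\R^n$. Extend
$P=c_1'+\ii c_2'$ and $Q=c_1'-\ii c_2'$ holomorphically to a
neighbourhood of $0\in\C^n$. Let
$$D_+=\{|\la|\le2\},\qquad D_-=\{|\la|\ge1/2\}\cup\{\infty\}.$$
We realize $P+\la Q$ separately over each disc, glue the two families,
and take the space of sections. All maps of $\C^{4n}$ below are germs
at $0$.

\smallskip
{\em Step 1: the gluing.} On $\C^{4n}$ take coordinates
$(u,\xi,q,\eta)$. Let $b_1,b_2$ be the constant bivectors of rank $2n$
with brackets $\{\xi_i,u^j\}=\delta_i^j$ and
$\{\eta_i,q^j\}=\delta_i^j$, respectively. For $\la\in D_+$ and
$\la\in D_-$, respectively, put
\begin{align*}
\Pi^+_\la&=b_1+\la b_2,& \alpha^+_\la&=\alpha_{P+\la Q}(u,\xi),\\
\Pi^-_\la&=b_1+\la^{-1}b_2,& \alpha^-_\la&=\alpha_{Q+\la^{-1}P}(u,\xi).
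\end{align*}
For $\la\in\C^*$ define
$$\Delta_\la(u,\xi,q,\eta)=(u,\la\xi,q,\la^{-1}\eta),\qquad
H_\la=\ii\la^{-1}\sum_j\eta_j\,\beta^j_{P+\la Q}(u,\xi).$$
Let $E_\la$ be the time-one map of the flow $\dot g=\{H_\la,g\}$, the
bracket being that of $\Pi^+_\la$. It fixes $0$, because $H_\la$
vanishes there to second order. It preserves $\Pi_\la^+$, and by
(\ref{KW}) it preserves $\alpha_\la^+$. So
$T_\la=\Delta_\la\circ E_\la$ satisfies
\begin{equation}\label{glue}
(T_\la)_*\Pi^+_\la=\la\Pi^-_\la,\qquad
\alpha^-_\la\circ T_\la=\alpha^+_\la .
\end{equation}

Let $\kappa$ be coordinatewise conjugation. We claim that
\begin{equation}\label{real}
\kappa T_\la\kappa=T_\la^{-1}\qquad\text{for }|\la|=1.
\end{equation}
Write $\la=\zeta^2$. Then $\tau=\kappa\Delta_\la$ is the conjugation of
the real form on which $u,\zeta\xi,q,\zeta^{-1}\eta$ are real. On this
real form the bivector $\zeta^{-1}\Pi_\la^+$ is real, and so is
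$$\beta_{P+\la Q}(u,\xi)=\beta_{\bar\zeta P+\zeta Q}(u,\zeta\xi).$$
Hence $\zeta H_\la$ is purely imaginary there, and the vector field
generating $E_\la$ is $\ii$ times a real one. Thus
$\tau E_\la\tau=E_\la^{-1}$, and
$\kappa T_\la\kappa=\tau E_\la\kappa=E_\la^{-1}\tau\kappa
=E_\la^{-1}\Delta_\la^{-1}$.

\smallskip
{\em Step 2: the linear problem.} The matrices $T'_\la=dT_\la(0)$
define a vector bundle on $\PP^1$. Its sections are the pairs
$\gamma^\pm$, holomorphic on $D_\pm$, with $\gamma^-=T'_\la\gamma^+$.
We show that this bundle is trivial. Its degree is zero because
$\det T'_\la=1$. By the Birkhoff--Grothendieck theorem it is enough to
show that a section vanishing at $\infty$ is zero.

Replace the components $u^\pm$ of the section by
$x^\pm=d\alpha^\pm_\la(0)\gamma^\pm$. This change is invertible on
$D_\pm$. The linearized flow has $\dot x=0$, $\dot\eta=0$,
$\dot\xi=-\ii\la^{-1}\eta$, and $\dot q$ linear in $x,\xi$. Therefore
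$$x^-=x^+,\quad \eta^-=\la^{-1}\eta^+,\quad
\xi^-=\la\xi^+-\ii\eta^+,\quad q^-=q^++\rho_\la(x^+,\xi^+,\eta^+),$$
where $\rho_\la$ is linear. By Liouville's theorem $x^+=0$, the
function $\eta^+$ is constant, and $\la\xi^+-\ii\eta^+=0$. Setting
$\la=0$ gives $\eta^+=0$. Then $\xi^+=0$, and finally $q^+=0$.

Consequently $T'_\la=A_-(\la)A_+(\la)^{-1}$, with $A_\pm$ holomorphic
and invertible near $D_\pm$.

\smallskip
{\em Step 3: the nonlinear problem.} Let $\mathcal W$ be the Banach
algebra of Laurent series $\sum a_k\la^k$ with
$\sum|a_k|2^{|k|}<\infty$. Let $\mathcal W_+$ and $\mathcal W_-$ be the
subalgebras of series with $k\ge0$ and with $k\le0$. The map
$$\mathcal W_+^{4n}\oplus\mathcal W_-^{4n}\to\mathcal W^{4n},\qquad
(\gamma^+,\gamma^-)\mapsto\gamma^--T(\gamma^+),$$
is holomorphic near $0$. Its differential at $0$ is
$A_-(A_-^{-1}\gamma^--A_+^{-1}\gamma^+)$. This operator is onto, with
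kernel $\{(A_+v,A_-v):v\in\C^{4n}\}$.

By the implicit function theorem, the zeros of the map near $0$ form a
complex manifold $S$ of dimension $4n$. The evaluation maps
$e^\pm_\la:S\to\C^{4n}$, $\la\in D_\pm$, have differentials
$A_\pm(\la)$ at $0$. After shrinking $S$ they are all local
biholomorphisms.

By (\ref{glue}), the two expressions for each of
$$\Pi_\la=(e^+_\la)^*\Pi^+_\la=\la\,(e^-_\la)^*\Pi^-_\la,\qquad
p=\alpha^+_\la\circ e^+_\la=\alpha^-_\la\circ e^-_\la$$
agree on $D_+\cap D_-$. By Liouville's theorem $p$ is independent of
$\la$, and $\Pi_\la=\Pi_0+\la\Pi_\infty$ with
$$\Pi_0=(e_0^+)^*b_1,\qquad\Pi_\infty=(e^-_\infty)^*b_1.$$
All $\Pi_\la$ are Poisson, and $p_*\Pi_\la=P+\la Q$ by (\ref{KW}).

The bivectors $\Pi_0,\Pi_\infty$ have constant rank $2n$, and their sum
is nondegenerate. So their symplectic foliations are complementary and
make $S$ locally a product $S_0\times S_\infty$. Split the equation
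$[\Pi_0,\Pi_\infty]=0$ according to the number of indices along each
factor. The two parts say that $\Pi_0$ is constant along $S_\infty$ and
that $\Pi_\infty$ is constant along $S_0$. Thus $S$ is a product of two
symplectic manifolds.

\smallskip
{\em Step 4: the real points.} By (\ref{real}), the formula
$$\sigma(\gamma^+,\gamma^-)(\la)=
\bigl(\kappa\gamma^-(1/\bar\la),\ \kappa\gamma^+(1/\bar\la)\bigr)$$
defines an antiholomorphic involution of $S$. We have
$e_0^+\circ\sigma=\kappa\circ e^-_\infty$. Hence $\sigma$ interchanges
$\Pi_0$ and $\Pi_\infty$ up to conjugation, and $p\circ\sigma=\bar p$.

Let $y$ be Darboux coordinates on $S_0$. Then
$y'=\overline{y\circ\sigma}$ are Darboux coordinates on $S_\infty$, and
the fixed set of $\sigma$ is $M=\{y'=\bar y\}$. The chart $y$ makes $M$
a holomorphic symplectic manifold, on which $\Pi_0,\Pi_\infty$ become
$c,\bar c$. The map $p|_M$ is real and pushes $c$ forward to $P$.

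The formula $p=\alpha_P\circ e_0^+$ shows that $p$ is a submersion
along each leaf of $\Pi_0$. So $dp$ maps $T^{1,0}M$ onto $\C^n$, which
means that $p|_M$ is a submersion with $CR$-generic fibres. Shrinking
$M$ makes the fibres connected. q.e.d.

\abz{2.3. Remark.}
At a common zero of $c_1',c_2'$ the dimension $2n$ is the least
possible for a $CR$-generic realization. Indeed, the $(1,0)$-parts of
the covectors pulled back by $p$ form an $n$-dimensional subspace that
is isotropic for $c$.

\section{Polynomial families of nilpotent elements}

In this section and the next one $\g$ is reductive, as in 1.5. We write
$Y$ for a smooth irreducible algebraic variety.

\abz{3.1. Definition.}
A morphism $v:Y\to\N$ maps a dense open subset of $Y$ into a single
orbit $O$. We put $\Omega(v)=v^*\omega_O$. This is a rational $2$-form
on $Y$, and $\Omega(tv)=t\,\Omega(v)$ for every constant $t\in\C$.

\medskip
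Let $\mathcal P$ be a conjugacy class of parabolic subalgebras. The
tangent space of $\mathcal P$ at $\p$ is $\g/\p$. It is dual to the
orthogonal complement $\p^\perp$, which is the nilradical of $\p$. The
next lemma is a form of the fact that the Steinberg variety is
isotropic (cf.\ \cite[Chapter 3]{CG}).

\abz{3.2. Lemma.}
{\em Let $v:Y\to\N$ and $\phi:Y\to\mathcal P$ be morphisms with
$v(y)\in\phi(y)^\perp$ for all $y$. Then the $1$-form
$\theta=\langle v,d\phi\rangle$ satisfies $d\theta=-\Omega(v)$.}

\pf Work in a small connected analytic neighbourhood of a point $y_0$,
on which $v$ takes values in one orbit. Put $e=v(y_0)$. Write
$v=\Ad(g)e$ with a holomorphic map $g$ to $G$, and define $\phi_0$ by
$\phi=\Ad(g)\phi_0$. Then $e\in\phi_0(y)^\perp$ for all $y$, and
$$\theta=\langle e,g^{-1}dg\rangle+\langle e,d\phi_0\rangle .$$

The parabolic subgroup with Lie algebra $\p_0=\phi_0(y_0)$ has finitely
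many orbits on $\mathcal P$. So on a dense open subset $\phi_0$ takes
values in one of them. There the values of $d\phi_0$ lie in the image
of $\p_0$ in $\g/\phi_0(y)$. Since $e\in\p_0^\perp$, the second term
vanishes.

By the Maurer--Cartan equation, the differential of the first term is
$-v^*\omega_O$. q.e.d.

\abz{3.3. Proposition.}
{\em Let $v_\la:Y\to\N$ be a family of morphisms which is a homogeneous
polynomial of degree $d$ in $\la\in\C^2$. Then $\Omega(v_\la)$,
$\la\ne0$, is also a homogeneous polynomial of degree $d$ in $\la$.}

\medskip
Note that the orbit occurring in the definition of $\Omega(v_\la)$ may
change with $\la$.

\pf Let $O$ be the orbit containing $v_{(1,t)}(y)$ for generic $(y,t)$.
The Jacobson--Morozov parabolic subalgebra $\p(e)$ of $e\in O$ is
stable under the centralizer of $e$ and satisfies $e\in\p(e)^\perp$
(see \cite[Chapter 3]{CG}). So $e\mapsto\p(e)$ is a morphism from $O$
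to a class $\mathcal P$. By composition we get a rational map
$$\phi:Y\times\PP^1\dashrightarrow\mathcal P.$$

The source is smooth and the target is projective, so the indeterminacy
locus has codimension at least two. Its projection to $Y$ is a proper
closed subset, which we remove. Now $\phi$ is a morphism. By
continuity, $v_\la(y)\in\phi(y,[\la])^\perp$ for all $y$ and all
$\la\ne0$.

Put $\theta_\la=\langle v_\la,d\phi(\cdot,[\la])\rangle$, the
differential being taken along $Y$. The value of $\theta_\la$ on a
fixed tangent vector is a regular function on $\C^2\setminus\{0\}$,
homogeneous of degree $d$. Hence it is a polynomial of degree $d$. By
Lemma 3.2, $\Omega(v_\la)=-d\theta_\la$ for every $\la\neq0$. q.e.d.

\abz{3.4. Corollary.}
{\em Let $a$ be regular nilpotent. If $v:Y\to\N$ is a morphism such
that $v+ta$ takes values in $\N$ for all $t\in\C$, then
$\Omega(v)=0$.}

\pf Apply Proposition 3.3 to $\la_1a+\la_2v$. Since $a$ is constant,
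$\Omega(a)=0$, and we get $\Omega(a+tv)=t\,\Omega(v)$.

Fix a point $y$ at which $\Omega(v)$ is regular. The regular orbit $O$
is open in $\N$. So for small $t$ the map $a+tv$ sends a neighbourhood
of $y$ into $O$. Its differential is $t\,dv$, and $\omega_O$ is
continuous near $a$. Hence $\Omega(a+tv)_y=O(t^2)$ as $t\to0$, which
forces $\Omega(v)_y=0$. q.e.d.

\section{Diagonal reductions of products of orbits}

\abz{4.1.}
Let $O_1,\dots,O_N\subset\g$ be arbitrary orbits, and let $G$ act
diagonally on $X=O_1\times\dots\times O_N$. Write $\omega_i$ and
$\pi_i$ for the symplectic form and the Poisson bivector of the $i$-th
factor. Fix pairwise nonproportional nonzero linear forms
$\ell_1,\dots,\ell_N$ on $\C^2$, and let $\Lambda$ be the union of
their kernels. Put
$$\pi_\la=\sum_i\ell_i(\la)\pi_i .$$
For $\la\notin\Lambda$ this bivector corresponds to the symplectic form
$\sum\omega_i/\ell_i(\la)$, and the action has the moment map
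$\mu_\la(x)=\sum x_i/\ell_i(\la)$.

Let $m_i=\prod_{j\ne i}\ell_j$ and
$$v_\la(x)=\sum_i m_i(\la)x_i=\ell_1(\la)\cdots\ell_N(\la)\,\mu_\la(x).$$
The {\em Gaudin family} $F$ consists of the coefficients of the
polynomials $\la\mapsto f_j(v_\la(x))$. Its members are homogeneous
$G$-invariant polynomials of positive degree.

For $x\in X$ let $K\subset T_xX$ be the tangent space to the $G$-orbit,
and let $\pi'_\la(x)$ be the push-forward of $\pi_\la$ to $T_xX/K$.

\abz{4.2. Theorem.}
{\em Let $\nu\notin\Lambda$ and let $a\in\g$ be regular. The components
of the map $\Psi_a=(F,\,F_a\circ\mu_\nu)$ are in involution for
$\pi_\nu$. Every nonempty fibre of $\Psi_a$ on $X$ has dimension
$\frac12\dim X$. In particular, $\Psi_a$ is a completely integrable
system on $X$.}

\pf Fix $x\in X$ and consider three subspaces of $T^*_xX$:
$$L=\operatorname{span}dF,\qquad
L_a=\operatorname{span}d(F_a\circ\mu_\nu),\qquad
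B=\{d\langle\mu_\nu,\xi\rangle:\xi\in\g\}.$$
We have $L\subset K^\perp$ and $L_a\subset B$. Since
$\pi_\nu^\sharp B=K$, the spaces $B$ and $K^\perp$ are orthogonal for
$\pi_\nu$. The space $L_a$ is isotropic because $\mu_\nu$ is a Poisson
map.

By (\ref{ker}), $d(f_j\circ\mu_\la)\in\ker\pi'_\la$ for
$\la\notin\Lambda$. These covectors span $L$ when $\la$ runs through
any dense subset of $\C^2\setminus\Lambda$. So $L$ is contained in the
space $L_0$ of Lemma 1.4 for the pencil $\pi'_\la(x)$, and $L$ is
isotropic. This proves involutivity. It follows that the image of
$\Psi_a$ has dimension at most $\frac12\dim X$, so the fibres have
dimension at least $\frac12\dim X$.

For the opposite inequality consider the cone
$$Z_a=\Psi_a^{-1}(0)\cap\prod_i(\cl O_i)^\infty\subset\g^N.$$
By 1.6, it contains the asymptotic cone of the closure of any fibre. It
is therefore enough to show that $\dim Z_a\le\frac12\dim X$.

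The dimension of the cone $Z_a$ is its local dimension at the origin,
so it is upper semicontinuous in $a$. It does not change if $a$ is
conjugated or multiplied by a nonzero scalar. By 1.5 we may thus assume
that $a$ is regular nilpotent.

Take an irreducible component of $Z_a$. It has a smooth dense open
subset $Y$ contained in a product $X'$ of nilpotent orbits with
$\dim X'\le\dim X$. On $Y$ all the maps $v_\la$ and $\mu_\nu+ta$ take
values in $\N$. We claim that
$$\Omega(v_\la)=\sum_i m_i(\la)\,\Omega(x_i).$$
By Proposition 3.3 both sides are homogeneous polynomials of degree
$N-1$. They agree on each of the $N$ lines $\ell_i=0$, since there
$v_\la=m_i(\la)x_i$. So they are equal.

Set $\la=\nu$ and divide by $\ell_1(\nu)\cdots\ell_N(\nu)$. By
Corollary 3.4,
$$\sum_i\Omega(x_i)/\ell_i(\nu)=\Omega(\mu_\nu)=0 .$$
The left side is the restriction to $Y$ of a symplectic form on $X'$.
Hence $\dim Y\le\frac12\dim X'\le\frac12\dim X$. q.e.d.

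\medskip
For $N=1$ the family $F$ is constant on $X$, and we obtain the
following.

\abz{4.3. Corollary.}
{\em For every regular $a\in\g$, the family $F_a$ is a completely
integrable system on every orbit.}

\abz{4.4. Theorem.}
{\em There are a number $R_0$ and a nonempty Zariski open set
$X^\circ\subset X$ such that $\rank\pi'_\la(x)=R_0$ for all
$x\in X^\circ$ and all $\la\ne0$. At these points the differentials of
the Gaudin family span the sum of the kernels of the $\pi'_\la(x)$,
$\la\ne0$.}

\pf Consider the open set on which $\dim K$ is maximal. Let $R_0$ be
the maximum of $\rank\pi'_\la(x)$ over this set and over all $\la$.
Choose $\nu\notin\Lambda$ for which it is attained, and choose a
regular $a$.

Let $W$ be the closure of $\mu_\nu(X)$. Each fibre of $f$ consists of
finitely many orbits. So a generic fibre of $f|_W$ has the same
dimension as a generic orbit in $W$. By this remark, Theorem 4.2 and
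generic smoothness, we can shrink our open set to a set $X^\circ$ on
which the following hold:
\begin{itemize}
\item[(a)] $\rank\pi'_\nu(x)=R_0$;
\item[(b)] $L+L_a$ is lagrangian for $\pi_\nu$;
\item[(c)] $w=\mu_\nu(x)$ is a smooth point of $W$, and the kernel of
$df$ on $T_wW$ is $[\g,w]$.
\end{itemize}

We first check that $K^\perp\cap B\subset L$. If
$d\langle\mu_\nu,\xi\rangle\in K^\perp$, then $\xi$ annihilates
$d\mu_\nu(K)=[\g,w]$. By (c), the restriction of $\xi$ to $T_wW$ is a
combination of the $df_j$. So $d\langle\mu_\nu,\xi\rangle$ is a
combination of the $d(f_j\circ\mu_\nu)$, which lie in $L$.

Now let $\alpha\in K^\perp$ be $\pi_\nu$-orthogonal to $L$. It is also
orthogonal to $L_a\subset B$. By (b), $\alpha=l+l'$ with $l\in L$ and
$l'\in L_a$. Then $l'=\alpha-l\in K^\perp\cap B\subset L$, and so
$\alpha\in L$.

Thus $L$ is maximal isotropic for $\pi'_\nu$. Since $L\subset L_0$ and
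$L_0$ is isotropic, we have $L=L_0$. By (a) and Lemma 1.4, all
$\pi'_\la(x)$ with $\la\neq0$ have rank $R_0$. q.e.d.

\section{Ranks of the reduced bivectors}

Now let $\g$ be any finite-dimensional complex Lie algebra. Write
$\xi\cdot z$ for the coadjoint action and $\g^z$ for the stabilizer of
$z\in\g^*$. The index of $\g$ is $\ind\g=\min_z\dim\g^z$. For
$z,w\in\g^*$ let
$$(\g^w)^z=\{\xi\in\g^w:\ \langle z,[\xi,\g^w]\rangle=0\}$$
be the stabilizer in $\g^w$ of the restriction of $z$ to $\g^w$.

Let $O_1\ni z$ and $O_2\ni w$ be coadjoint orbits. Put
$\pi_\la=\la_1\pi_1+\la_2\pi_2$ on $O_1\times O_2$, and define $K$ and
$\pi'_\la$ as in 4.1. The next computation is a pointwise version of
those in \cite{Bo,Pa2}. It does not need local freeness.

\abz{5.1. Proposition.}
{\em Let $h=\dim(\g^z\cap\g^w)$. At the point $(z,w)$ we have
\begin{gather*}
\corank\pi'_\la=\dim\g^{\la_2z+\la_1w}-h\qquad(\la_1\la_2\ne0),\\
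\corank\pi'_1=\dim(\g^w)^z-h,\qquad\corank\pi'_2=\dim(\g^z)^w-h .
\end{gather*}
In particular, $\dim(\g^w)^z\ge\min_{t\ne0}\dim\g^{z+tw}$.}

\pf The cotangent space consists of the pairs
$(\xi,\eta)\in\g/\g^z\oplus\g/\g^w$. Up to a common sign,
$\pi_\la^\sharp(\xi,\eta)=(\la_1\xi\cdot z,\ \la_2\eta\cdot w)$. Also
$$K=\{(\zeta\cdot z,\zeta\cdot w):\zeta\in\g\},\qquad
K^\perp=\{(\xi,\eta):\xi\cdot z+\eta\cdot w=0\}.$$

Let $\la_1\la_2\ne0$. By (\ref{ker}), $\ker\pi'_\la$ consists of the
pairs $(\zeta/\la_1,\zeta/\la_2)$ with $\zeta\cdot(\la_2z+\la_1w)=0$.
Such a pair is zero exactly when $\zeta\in\g^z\cap\g^w$. This gives the
first formula.

The kernel of $\pi'_1$ consists of the pairs in $K^\perp$ with
$\xi\cdot z\in\g^w\cdot z$. The map $(\xi,\eta)\mapsto\xi\cdot z$
identifies it with $(\g^w\cdot z)\cap(\g\cdot w)$. Since $\g\cdot w$ is
the annihilator of $\g^w$, this intersection equals $(\g^w)^z\cdot z$.
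Its dimension is $\dim(\g^w)^z-h$. The third formula is symmetric to
the second.

The final inequality is the semicontinuity of the rank in $\la$. q.e.d.

\abz{5.2. Corollary} (Elashvili's conjecture).
{\em If $\g$ is reductive of rank $r$, then $\ind\g^w=r$ for every
$w\in\g^*$.}

\pf The inequality in 5.1 gives $\dim(\g^w)^z\ge r$ for all $z$, so
$\ind\g^w\ge r$.

Apply Theorem 4.4 to a regular orbit $O_1$ and the orbit $O_2$ of $w$.
Conjugating a point of $X^\circ$, we find $z\in O_1$ such that the
corank of $\pi'_\la$ at $(z,w)$ is independent of $\la\ne0$. For small
$t$ the element $z+tw$ is regular. So $\dim(\g^w)^z=r$ by 5.1. q.e.d.

\section{Main theorem: completeness of reductions for all coadjoint
orbits}

\abz{6.1.}
Let $\g_0$ be a real Lie algebra with complexification $\g$, and let
$G_0,G$ be the corresponding simply connected groups. The bar denotes
conjugation in $\g^*$ with respect to $\g_0^*$. Put $r=\ind\g$ and
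\begin{gather*}
\Sing\g^*=\{z:\dim\g^z>r\},\\
\mathcal C=\{z:\ \la_1z+\la_2\bar z\in\Sing\g^*
\text{ for some }\la\in\C^2\setminus\{0\}\}.
\end{gather*}
The set $\mathcal C$ is the incompleteness set of \cite{Pa1}. It is
contained in the set $\mathcal R$ excluded there.

Let $M\subset\g^*$ be a coadjoint $G$-orbit with its holomorphic
symplectic structure $J$. It is called regular if it does not meet
$\Sing\g^*$. Put
$$s=\min\{\dim\g^{z+t\bar z}:\ z\in M,\ t\in\C^*\}.$$

Let $U\subset M$ be a nonempty open set. Let $p:U\to U'$ be a
surjective submersion whose fibres are the connected components of the
intersections of $G_0$-orbits with $U$. Such a $p$ exists near every
point whose $G_0$-orbit has the largest dimension occurring in $M$.
Since $c$ is $G_0$-invariant, $J|_U$ has a reduction $J'$ on $U'$.

\abz{6.2. Theorem.}
{\em
\begin{itemize}
\item[(i)] If $\g$ is reductive, then $J'$ is complete for every real
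form $\g_0$, every orbit $M$ and every $U$. More precisely, it is
complete at $p(z)$ for all $z\in U$ outside a nowhere dense real
algebraic subset of $M$.
\item[(ii)] For arbitrary $\g$ and $M$, the structure $J'$ is complete
at $p(z)$ if and only if
$$\dim\g^{z+t\bar z}=s\ \text{ for all }t\in\C^*\qquad\text{and}\qquad
\dim(\g^{\bar z})^z=s .$$
Its corank at such a point is $s-\dim(\g^z\cap\g^{\bar z})$.
\item[(iii)] If $M$ is regular, then $J'$ is complete at $p(z)$ if and
only if $z\notin\mathcal C$. If $\codim\Sing\g^*\ge2$, then
$\mathcal C$ is a proper real algebraic subset of $\g^*$, and $J'$ is
complete for every orbit not contained in $\mathcal C$. If
$\codim\Sing\g^*=1$, then $\mathcal C=\g^*$.
\item[(iv)] Suppose that $J'$ is complete. The realization $J$ is
minimal if and only if $\dim\g^z=s$ for $z\in M$. This holds for all
regular orbits. If $\g$ is simple, it holds for no other orbit except
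$\{0\}$.
\end{itemize}}

\pf The set $\widetilde M=\{\bar z:z\in M\}$ is again a coadjoint
orbit. The map $\iota(z)=(z,\bar z)$ embeds $M$ in
$X=M\times\widetilde M$ as a totally real submanifold of half the real
dimension. Since $X$ is connected, the image of a nonempty open subset
of $M$ lies in no proper analytic subset of $X$.

The complexified differential of $\iota$ identifies
$T_z^\C M=T^{1,0}_zM\oplus T_z^{0,1}M$ with
$T_zM\oplus T_{\bar z}\widetilde M$. The structure constants of $\g_0$
are real, so it takes $c,\bar c$ to $\pi_1,\pi_2$ and $T_z^\C\K$ to
$K$. Consequently
\begin{equation}\label{id}
(\la_1c'+\la_2\bar c')(p(z))=\pi'_\la(z,\bar z).
\end{equation}
The space $K$ projects onto the second summand, so $\K$ is
$CR$-generic. The number $h=\dim(\g^z\cap\g^{\bar z})=\dim\g-\dim K$ is
constant on $U$.

\smallskip
(i) Apply Theorem 4.4 to $X$, with $\ell_i(\la)=\la_i$. The preimage
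under $\iota$ of $X\setminus X^\circ$ is a nowhere dense real algebraic
subset of $M$. Outside it, all the bivectors (\ref{id}) with $\la\ne0$
have rank $R_0$. By semicontinuity, $R_0$ is the largest rank attained
in $J'$.

\smallskip
(ii) By analyticity, the minimum defining $s$ is attained on $U$. By
(\ref{id}) and Proposition 5.1, the least corank attained in $J'$ is
$s-h$. Conjugation gives $\dim(\g^z)^{\bar z}=\dim(\g^{\bar z})^z$. So
the displayed conditions say exactly that every bivector (\ref{id})
with $\la\neq0$ has corank $s-h$.

\smallskip
(iii) If $M$ is regular, then $z+t\bar z$ is regular for small $t$, and
$s=r$. By the inequality in 5.1,
$$r\le\dim(\g^{\bar z})^z\le\dim\g^{\bar z}=r.$$
So the second condition in (ii) always holds, and the first one means
that $z\notin\mathcal C$.

Consider the pairs $(z,w)$ such that $\la_1z+\la_2w\in\Sing\g^*$ for
some $\la\neq0$. They form a Zariski closed set, because $\PP^1$ is
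complete. Its dimension is at most $\dim\g+\dim\Sing\g^*+1$. If
$\codim\Sing\g^*\ge2$, this set is proper, and so is its trace
$\mathcal C$ on the real form $w=\bar z$. An orbit not contained in
$\mathcal C$ is regular and meets $\mathcal C$ in a nowhere dense set.

If the codimension is one, the cone $\Sing\g^*$ contains the zero set
of a homogeneous polynomial of positive degree. This polynomial
vanishes at $\la_1z+\la_2\bar z$ for some $\la\neq0$, whatever $z$ is.

\smallskip
(iv) The space $T^{1,0}_z\K$ corresponds to
$K\cap T_zM=\g^{\bar z}\cdot z$. It is isotropic if and only if
\begin{equation}\label{min}
\langle z,[\g^{\bar z},\g^{\bar z}]\rangle=0,
\end{equation}
that is, $(\g^{\bar z})^z=\g^{\bar z}$. By (ii), at a point of
completeness this is equivalent to $\dim\g^z=s$. Such points are dense,
and (\ref{min}) is a closed condition. This proves the criterion. For a
regular orbit both numbers equal $r$.

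Let $\g$ be simple and $M\ne\{0\}$, and suppose that (\ref{min}) holds
on $U$. Then $\langle z,[\g^w,\g^w]\rangle=0$ on $\iota(U)$, and hence
for all $(z,w)\in X$. Since $M$ spans $\g^*$, the algebra $\g^w$ is
abelian. By Corollary 5.2, $\dim\g^w=\ind\g^w=r$. So $\widetilde M$ and
$M$ are regular. q.e.d.

\medskip
In the reductive case the first integrals of $J'$ are given by the same
polynomials on all orbits. Choose the invariants $f_j$ to be real on
$\g_0^*$, and write $z=x+\ii y$ with $x,y\in\g_0^*$.

\abz{6.3. Proposition.}
{\em Let $\g$ be reductive and let $M$ be any orbit. The coefficients
of the polynomials $t\mapsto f_j(x+ty)$ descend to functions on $U'$
that are in involution for all members of $J'$. At a generic point
their differentials span the sum of the kernels of the nonzero members
of $J'$, and this sum is maximal isotropic for each of them.}

\pf For real $t$ put $\zeta=(1-\ii t)^{-1}$ and
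$\la=(\zeta,\bar\zeta)$. Then $\mu_\la(z,\bar z)=2(x+ty)$. So
$f_j(x+ty)$ descends to a Casimir function of the real bivector
$\zeta c'+\bar\zeta\bar c'$. The coefficients in $t$ have the same
complex span as $F\circ\iota$. The assertions now follow from Theorem
4.4, Lemma 1.4 and (\ref{id}). q.e.d.

\abz{6.4. Example.}
For the Lie algebra of motions of the plane, $\Sing\g^*$ consists of
the functionals vanishing on the translations. It has codimension two.
This algebra is covered by 6.2(iii), but not by \cite{Pa1}.

\abz{6.5. Example.}
Part (i) does not extend to all Lie algebras, even to those with
$\codim\Sing\g^*\ge3$. Let $\g_0=\R^3\oplus\bigwedge^2\R^3$ be the free
two-step nilpotent algebra on three generators. Here $\Sing\g^*$ is the
annihilator of the centre, which has codimension three.

Let $M$ be an orbit whose restriction to the centre is real and
nonzero. Then $M$ is regular, but $z-\bar z\in\Sing\g^*$ for every
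$z\in M$. So $M\subset\mathcal C$, and by 6.2(iii) its reduction is
complete at no point.

\end{document}
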